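# Sorting X+Y in Optimal Quadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two lists $X$ and $Y$ of $n$ numbers, sorting $X+Y$ means listing the $n^2$ pairwise sums in order. It has been known since 1976 that $O(n^2)$ comparisons suffice, and open whether $O(n^2)$ time does.

We give a randomized self-reduction from sorting $X+Y$ to instances of polylogarithmic size. It has the following consequences:

- On the real-RAM with only additions and comparisons, $X+Y$ can be sorted by a Las Vegas algorithm in $O(n^2)$ expected time. This is optimal.
- The same bound holds for integers on the word-RAM, for every word size $w\ge\log n$.
- Real 4-SUM is solvable in $O(n^2)$ expected time.

## 1 Introduction

This paper is about sorting $X+Y$: given lists $X$ and $Y$ of $n$ real numbers, put the $n^2$ sums $x+y$ in increasing order. Fredman [12] attributes the question to Berlekamp, and it is Problem 41 of the Open Problems Project [6]. It arises in multiplying sparse polynomials and in the meet-in-the-middle algorithm for 4-SUM, and it reduces to several geometric problems [3].

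Mergesort takes $O(n^2\log n)$ time. Fredman showed that $O(n^2)$ comparisons are enough. Lambert [19] and Steiger and Streinu [24] gave explicit algorithms making this many comparisons, but they still take $O(n^2\log n)$ time. Kane, Lovett and Moran [18] found linear decision trees of depth $O(n\log^2n)$, which give no faster algorithm. *Can the logarithm be removed from the running time itself?*

Two of our steps use a lemma from the self-reduction for $k$-SUM of Lincoln, Vassilevska Williams, Wang and Williams [21]. They cut sorted lists into groups and show that one target value is relevant to few tuples of groups. They use this to save space. We use it to save time, with many targets at once.

### 1.1 Our Results

Our main technical result is a self-reduction that loses only a constant factor.

**Theorem 1 (Self-Reduction).** For some $d=\operatorname{polylog}n$, sorting $X+Y$ on lists of length $n$ reduces to $O(n^2/d^2)$ instances on lists of length $d$. The reduction never errs and uses $O(n^2)$ additional expected time.

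Two applications leave instances so small that a decision tree for them can be tabulated.

**Theorem 2.** There is a Las Vegas algorithm that sorts $X+Y$ in $O(n^2)$ expected time, for reals on the real-RAM and for integers on the word-RAM.

The output has $n^2$ entries, so this is optimal.

**Corollary 3.** For every fixed $k$ divisible by 4, real $k$-SUM is solvable in $O(n^{k/2})$ expected time.

**How the reduction works.** Section 4 replaces the reals by $O(n\log n)$-bit integers whose sums have almost the same order. The small instances arise there, through the Domination Lemma of [21].

We then cut the binary expansions of the sums at polylogarithmically many positions. Section 5 builds the tree of the resulting prefixes in constant time per sum, without ordering the children of any node. The Domination Lemma is used again, to resolve many carries at once.

Section 6 shows that the differences between siblings take few distinct values. We can therefore afford to sort those values by comparisons, which orders the children.

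## 2 Preliminaries

### 2.1 Sorting X+Y and Selection

Let $N=n^2$, and let $Z$ be the disjoint union of $X$ and $Y$. We identify a sum with its pair of indices and break ties lexicographically by that pair. The *row* of $x$ is $x+Y$, and the *column* of $y$ is $X+y$.

Logarithms are binary, $\tilde O$ hides factors polylogarithmic in $n$, and $B(s,r)=[s-r,s+r]$. We assume that $n$ is large and ignore the rounding of parameters.

**Lemma 4 (From [11]).** If $X$ and $Y$ are sorted, the sum of any given rank can be found with $O(n)$ comparisons and $O(n)$ other operations.

**Lemma 5 (From [19, 24]).** A deterministic polynomial-time algorithm sorts $X+Y$ with $O(n^2)$ comparisons, each involving at most four inputs.

### 2.2 Computational Model

*Computation on reals.* Reals may be added and compared. Subtraction is simulated by keeping formal differences. Reals are never multiplied or rounded. The machine also has $O(\log n)$-bit integer words, with the usual operations and a source of random words. In particular, $O(N)$ keys of $O(\log n)$ bits can be radix sorted in $O(N)$ time.

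*Computation on integers.* Every real number that we form is an integer combination of inputs, of magnitude at most $n^{O(1)}$ times the largest input magnitude. For one-word integer inputs, the algorithm therefore runs on the word-RAM.

*Failures.* "With high probability" means with probability $1-O(1/n)$. The reduction checks its output. It falls back on mergesort if the check fails or if it has used $n^2\log n$ steps of its own. So we may assume that high-probability events occur.

### 2.3 Other Prior Work

For integers, general sorting gives $O(n^2\sqrt{\log\log n})$ expected time [16]. The recent polynomial speedups for 3-SUM [1] and for integer $k$-SUM with odd $k$ [5] do not cover sorting or even $k$.

A preprint of Mundhra [22] claims $O(n^2)$ time by inserting each row with a forward scan. Its analysis assumes that a scan passes at most $n$ entries. For $x_i=i/n$ and $y_j=j$, the $i$-th scan passes $\Theta(in)$ entries, so that algorithm takes cubic time.

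The work closest to Section 4 is the real-to-integer reduction for 3-SUM of Fischer, Polak and Schmidt [9]. They also connect the inputs by sampled differences, analyze this as in Borůvka's algorithm, and convert a few generators to integers. Their conversion uses the Frank–Tardos theorem [10], which is too slow for our $\tilde O(\sqrt n)$ generators. Other borrowed ideas are credited where they appear.

## 3 Building Blocks

### 3.1 Domination Lemma

Cut two sorted lists into at most $g$ groups of consecutive entries each. A *block* is the set of sums formed from one group of each list. A number $\gamma$ *crosses* a block if $\min<\gamma\le\max$.

**Lemma 6 (Domination Lemma for two lists, from [21]).** Every number crosses at most $2g$ blocks.

*Proof.* The maximum of block $(i,j)$ is at most the minimum of block $(i+1,j+1)$. So at most one block on each diagonal is crossed. ∎

**Corollary 7.** Let $\log n\le d\le n$, and let $\Gamma$ be a sorted list of at most $nd$ reals. We can find the element of $\Gamma$ nearest to $u-v$, for all $u,v\in Z$, using $O(n^2)$ time and $O(n^2/d^2)$ sorting instances of size $d$.

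*Proof.* Sort $Z$ and $-Z$, cut them into $g=\lceil2n/d\rceil$ groups, and sort every block. For each block, find by binary search the elements of $\Gamma$ that cross it, plus one more on each side. Merge these with the block. By Lemma 6 the additional time is $O(g^2\log n+g^2d^2+g|\Gamma|)=O(n^2)$. ∎

### 3.2 Repairing an Almost Sorted List

Part (a) below is standard in adaptive sorting [20].

**Lemma 8.** Consider a list of $k$ distinct keys.

(a) If deleting some $b$ keys leaves it sorted, it can be sorted in $O(k+b\log k)$ time.

(b) If all but $b$ keys are followed by their true successor, it can be sorted in $O(k+b\log^2k)$ time.

*Proof.* (a) Push the keys onto a stack. When the next key is smaller than the top, pop the top and set both aside. Each such pair contains one of the $b$ keys. Sort the keys set aside and merge them with the stack.

(b) Cut the list into chunks of length $\log k$ and sort the chunks by their first keys. All but $b$ chunks are intervals of the sorted order, and these are now correctly ordered. Apply (a). ∎

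## 4 From Reals to Long Integers

**Theorem 9.** For every constant $c$ there is $d=\operatorname{polylog}n$ for which the following holds. Using $O(n^2)$ expected time and $O(n^2/d^2)$ sorting instances of size $d$, we can compute lists $X',Y'$ of nonnegative $O(n\log n)$-bit integers with distinct sums. The orders of $X+Y$ and $X'+Y'$ agree outside a set $\mathcal B$ of index pairs with $\mathbb E|\mathcal B|=O(N/\log^cn)$.

### 4.1 A Spanning Tree of Approximate Equations

For $F\subseteq Z$, give each pair $u,v\in Z$ the weight $\operatorname{dist}(u-v,F-F)$. Let $G(\delta)$ be the graph of pairs of weight at most $\delta$.

A *quadruple* $q=(x,y,\bar x,\bar y)$ consists of two sums, and its *gap* is $\Delta_q=x+y-\bar x-\bar y$. It has two *matchings*, $\{x\bar x,y\bar y\}$ and $\{x\bar y,y\bar x\}$. Call $q$ *routed* if each pair of one of its matchings is connected in $G(|\Delta_q|)$.

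The $\sqrt n$-size sample below is reminiscent of random restrictions of three-query locally correctable codes [7].

**Lemma 10.** Let $\varepsilon=1/\operatorname{polylog}n$. We can sample a set $F$, of size $\tilde O(\sqrt n)$ with high probability, with the following property. For every fixed permutation $\pi$ of $X\times Y$, the expected number of quadruples $((x,y),\pi(x,y))$ that are not routed is $O(\varepsilon N)$.

*Proof.* Put $\tau=\sqrt{n/\varepsilon}$ and $p=\tau\log^2n/(\varepsilon n)$. In each of $3\log n$ rounds, draw independent samples $F_1,F_2\subseteq Z$ at rate $p$. Let $F$ be the union of all samples.

Call $q$ *heavy* on an unbarred and a barred position if more than $\tau$ of the $N$ quadruples agree with it in both. An element in a given position has at most $n/\tau$ heavy partners in another position. Also, either sum of $q$ determines $q$. So at most $4n(n/\tau)^2=4\varepsilon N$ quadruples have two heavy pairs sharing a position. Discard them.

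For every other $q$, fix a matching that contains all its heavy pairs. The two pairs of this matching are its *demands*. A demand is *open* if its ends are disconnected in $G(|\Delta_q|)$, computed from the rounds so far.

Before each round, assign every open demand to the end $u$ with the smaller component, of size $s$ say. Put demands in the same *pile* if they agree on $u$, on the positions of $u$ and its partner, and on $\lfloor\log s\rfloor$. There are $O(n\log n)$ piles. Order each by $|\Delta_q|$.

For a demand in a pile, let $a$ be the other summand of the sum containing $u$. Let $b$ be the summand of the opposite sum that is not matched to $u$. Within the pile the $a$'s are distinct, and each $b$ occurs at most $\tau$ times. Call the demand *hit* if $a\in F_1$ and $b\in F_2$. A hit demand becomes an edge of $G(|\Delta_q|)$.

Suppose $b$ occurs $m_b$ times among the first $h$ demands of a pile. As $p\tau\ge1$, the probability that none of them is hit is
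$$\prod_b\bigl(1-p(1-(1-p)^{m_b})\bigr)\le e^{-ph/(2\tau)}.$$
So at most $2\tau/p$ demands precede the first hit in expectation.

For the first hit and every later demand in its pile, $\lfloor\log s\rfloor$ increases at $u$. This happens at most $2\log(2n)$ times to one demand. A demand that stays open must therefore precede the first hit in some round. The expected number of these is $O(n\log^2n\cdot\tau/p)=O(\varepsilon N)$. ∎

### 4.2 Building the Integer Lists

The next lemma shrinks huge ratios while preserving linear relations. Its proof is in Appendix A.

**Lemma 11 (Rescaling).** Let $m,M=\tilde O(\sqrt n)$, $\phi\in\mathbb R^m$ and $r\in\mathbb R^{2n-1}$. Let $c_1,\dots,c_M\in\mathbb Z^m$ have $\ell_1$-norm at most $16n$. Call the numbers $\langle c_k,\phi\rangle$ and $r_e$ *atoms*.

Given the atoms and the $c_k$, we can compute in $O(n^2)$ time, with high probability, integer vectors $\phi',r'$ with $O(n\log n)$-bit entries and the following properties. Write $a'$ for the atom $a$ evaluated at $(\phi',r')$.

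1. If $a=0$, then $a'=0$.
2. If $a\ne0$, there is $\lambda>0$ such that $|b'-\lambda b|\le12n^{-3}\lambda|a|$ for all atoms $b$ with $|b|\le|a|$.

*Proof of Theorem 9.* Take $F$ from Lemma 10 with $\varepsilon=\log^{-c-1}n$, and list its elements as $\phi\in\mathbb R^m$. Since $|F-F|=\tilde O(n)$, Corollary 7 computes all weights with $d=\operatorname{polylog}n$. Find a minimum spanning tree in $O(n^2)$ time and root it.

Each tree edge $e=uv$ gives an equation $u-v=f_1-f_2+r_e$, where $f_1,f_2\in F$ and $|r_e|$ is its weight. Summing along root paths gives, for every quadruple,
$$\Delta_q=\langle c(q),\phi\rangle+\sum\pm r_e,\qquad \|c(q)\|_1\le16n. \tag{1}$$
The sum may be taken over the two tree paths of either matching. Paths in a minimum spanning tree minimize the largest weight. So for routed $q$ the sum has at most $4n$ terms, each of magnitude at most $|\Delta_q|$.

Define a *random quadruple* as follows. Choose uniformly a rank $i$, an exponent $j\in\{0,\dots,\lceil\log N\rceil\}$, and a shift $s\in[1,2^j]$. Take the sums of ranks $i$ and $i+s\bmod N$.

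Using Lemma 4, draw $M=m\log n/\varepsilon$ random quadruples $q_1,\dots,q_M$. Apply Lemma 11 with $c_k=c(q_k)$. Give the root the value 0, and use the edge equations with $(\phi',r')$ to give every element of $Z$ an integer value. This takes $O(n)$ time per element. The new gaps $\Delta'_q$ satisfy (1) with $(\phi',r')$.

*A fresh random quadruple $q_0$ keeps the sign of its gap with probability $1-O(\varepsilon)$.* We use the pigeonhole argument of [18]. Let $c_0=c(q_0)$. Call $k\in\{0,\dots,M\}$ *exceptional* if $c_k$ is not a $\{0,\pm1\}$-combination of other vectors $c_l$ with $|\langle c_l,\phi\rangle|\le|\langle c_k,\phi\rangle|$.

The exceptional vectors have distinct subset sums, since otherwise the largest member of a dependency would not be exceptional. There are only $n^{O(m)}$ possible subset sums, so $O(m\log n)$ indices are exceptional. By symmetry, 0 is exceptional with probability $O(\varepsilon)$. Each shift is a permutation, so $q_0$ is also routed with probability $1-O(\varepsilon)$.

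If $q_0$ is routed and not exceptional, then $\Delta=\Delta_{q_0}$ is a signed sum of at most $5n$ atoms, each of magnitude at most $5n|\Delta|$. The same identity holds for $\Delta'$. If $\Delta=0$, then $\Delta'=0$. Otherwise Lemma 11, applied to the largest of these atoms, gives $|\Delta'-\lambda\Delta|\le300\lambda|\Delta|/n$. In both cases the signs agree.

Now replace the integers $x'_i,y'_j$ by $n^2x'_i+ni$ and $n^2y'_j+j$, for $0\le i,j<n$, and shift them to be nonnegative. This implements our tie-breaking rule.

We finish as in monotonicity testing [8]. Give weight $1/(k-i)$ to each pair of ranks $i<k$ whose order has changed. A given pair is drawn with probability $\Omega(1/((k-i)N\log n))$, so the expected total weight is $O(\varepsilon N\log n)$. Let $\mathcal B$ consist of the ranks incident to weight at least $1/2$. Then $\mathbb E|\mathcal B|=O(N/\log^cn)$.

If $i<k$ is inverted, every rank between them is inverted with $i$ or with $k$. Together $i$ and $k$ are then incident to weight at least 1, so one of them lies in $\mathcal B$. ∎

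## 5 The Cell Tree in Quadratic Time

In Sections 5 and 6, $X$ and $Y$ are lists of nonnegative integers with distinct sums in $[0,2^L)$, where $L=O(n\log n)$. Fix powers of two
$$2^L=R_0>R_1>\dots>R_C=1,\qquad C=\operatorname{polylog}n.$$

A *cell* of level $j$ is a nonempty set consisting of all sums $z$ with a given *index* $\lfloor z/R_j\rfloor$. A *family* of level $j$ is the set of level-$j$ cells inside one cell of level $j-1$, provided there are at least two. The families have fewer than $2N$ members in total.

The *cell tree* is the inclusion tree of the cells, with unary paths contracted and children unordered. We store the level of each family and one representative sum for each member.

**Theorem 12.** The cell tree can be built in $O(N)$ expected time.

Throughout this section, $\beta=\lceil\log^{2/3}n\rceil$ and $\kappa=2^\beta$. Thus $\kappa=n^{o(1)}$, and $\kappa$ exceeds every fixed power of $\log n$.

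### 5.1 Fingerprints and Signatures

Choose a random prime $Q\in[n^a,2n^a]$, for a large constant $a\ge30$. The *fingerprint* of a cell is its index modulo $Q$.

**Lemma 13.** After $O(N)$ preprocessing, the following hold with high probability.

(a) The sign of a sum of boundedly many terms $\pm R\lfloor u/R\rfloor$ or $\pm R$ can be found in $O(\log n)$ time. Here $u\in Z$ and the power of two $R\le2^L$ may vary between terms.

(b) The fingerprint of the level-$j$ cell of a given sum can be found in $O(1)$ time. At each level, distinct indices remain distinct modulo $Q$, and so do distinct differences of indices.

*Proof.* Tabulate powers of two modulo $Q$, and $\lfloor u/2^k\rfloor\bmod Q$ at every word boundary $k$. The value for any other $k$ then takes $O(1)$ time.

Let $S$ be a signed sum of $t$ terms. Let $S_k$ result from dividing each unsigned term by $2^k$ and rounding down. Then $S_0=S$, $S_{L+1}=0$, $|S_k-S/2^k|<t$ and $|S_k-2S_{k+1}|\le t$.

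Over all queries, there are $n^{O(1)}$ numbers $S_k-i$ with $|i|\le3t$, each of $O(L)$ bits. With high probability $Q$ divides none of the nonzero ones. The residue of $S_k$ then tells whether $|S_k|\le3t$, and if so gives its value.

If $|S_0|\le t$ we are done. Otherwise, binary search finds $k$ with $|S_k|>t\ge|S_{k+1}|$. This $S_k$ is known and has the sign of $S$.

For (b), the index of $x+y$ is $\lfloor x/R_j\rfloor+\lfloor y/R_j\rfloor$ plus a carry. For each $j$, use (a) to rank all numbers $x\bmod R_j$ and $R_j-(y\bmod R_j)$ together. A carry is then one comparison of ranks. Distinctness follows from the same union bound. ∎

For each level $j$, choose $a_j,a'_j\in\mathbb Z_Q$ independently and uniformly. The *$b$-bit field* of a level-$j$ cell of index $I$ is
$$\bigl\lfloor2^b\,((a_jI+a'_j)\bmod Q)/Q\bigr\rfloor .$$
We use lengths $b\in[\beta,27\log n]$. Two cells of one level have the same $b$-bit field with probability at most $2^{1-b}$.

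A *layout* specifies some levels and a field length for each, with total length $O(\log n)$. The *signature* of a sum under a layout concatenates the fields of its cells in order of level.

**Lemma 14.** Given $n^{o(1)}$ layouts and $O(N)$ preprocessing time, any signature can be computed in $O(\log n)$ time. Outside a fixed set of $O(N/\log n)$ sums, the time is $O(1)$.

*Proof.* The first bound follows from Lemma 13(b).

Fix a level and a length $b$, and let $\chi$ be the carry in the index of $x+y$. The field has the form $(\lfloor f_\chi(x)\rfloor+\lfloor g(y)\rfloor+\chi')\bmod2^b$. Here $f_0,f_1,g$ take $O(\log n)$-bit rational values in $[0,2^b)$, and $\chi'$ is the carry from their fractional parts.

Three carries matter: $\chi$, and $\chi'$ for each value of $\chi$. Each asks whether a number attached to $x$ plus a number attached to $y$ reaches a threshold. For each carry, sort both lists of attached numbers and cut them into $\kappa$ equal groups. By Lemma 6, the two group numbers decide the carry for all but $O(N/\kappa)$ sums. Over all levels and lengths, $O(CN\log n/\kappa)$ sums have an undecided carry. Flag them.

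For the other sums, a field is a function of $O(b)$ bits stored with $x$ and $O(b)$ bits stored with $y$. Each layout has $O(1)$ fields whose inputs exceed $\frac14\log n$ bits, and we compute these directly. The other fields form $O(1)$ runs with at most $\frac12\log n$ input bits each. We pack these bits in advance for each element and layout, and evaluate each run by one table lookup. ∎

### 5.2 Splitting into Small Cells

Make each sum a *pivot* independently with probability $\kappa^{-7}$. A cell is *live* if it contains a pivot, and *big* if it contains more than $\kappa^{90}$ pivots. With high probability:

- the root is big;
- every cell that is not live has at most $\kappa^8$ sums;
- every cell that is not big has at most $\kappa^{100}$ sums.

Let $t(z)$ be the first level at which the cell of $z$ is not big.

Binary search for $t(z)$ would cost $O(\log\log n)$ per sum. One signature can replace the search if it spends its bits at the levels where the cell of $z$ shrinks. We show that large, known classes of sums can share such a layout.

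**Lemma 15.** All values $t(z)$ can be computed in $O(N)$ expected time.

*Proof.* Store the live cells and their pivot counts in a hash table. With each live cell that is not big, store the common value of $t$ on it. This handles the pivots.

For any other sum $z$, let $e=e(z)$ be the first level at which its cell is not live. Say that level $j$ *settles* $z$ if its cell at level $j-1$ is live and its cell at level $j$ is not big. In $O(1)$ time we can test this and, if it holds, obtain $t(z)$. Level $e$ always settles $z$ and can be found by binary search. So it suffices to settle all but $O(N/\log n)$ sums, in expectation, by other means.

*Plans.* A *plan* is a sequence $h_1,\dots,h_C$ of nonnegative multiples of $\beta$ with sum at most $9\log n$. Its layout has $3h_j$ bits at level $j$. There are at most $(C+1)^{9\log n/\beta}=\kappa^{o(1)}$ plans.

To *try* a plan on $z$, find the pivot $p$ whose signature shares the longest prefix with that of $z$, breaking ties by a fixed rule. Test two levels: $t(p)$, and the level of the first differing field. The trial *fails* if neither settles $z$.

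We sort the pivots' signatures under all plans in advance. One trial then takes polylogarithmic time. A batch with $O(1)$ trials per sum takes $O(N)$ time, by Lemma 14 and radix sorting on (plan, signature).

*Classes.* Let $K=\kappa^6$. Make each sum an *anchor* independently with probability $1/(n\kappa)$, by sampling ranks. Call a sum *marked* if it is within $K$ ranks of an anchor. Lemma 4 and a binary search in each row list the sums near one anchor in $\tilde O(n)$ time. This is $o(N)$ expected time in total.

For each $x$, minimize $|x+y^*-p|$ over anchors $p$ and sums $x+y^*$ within $K$ ranks of $p$. Call the minimum $\delta(x)$ and its anchor $p(x)$. If there is no candidate, put $\delta(x)=\infty$.

A *row class* consists of the sums $x+y$ with given $p(x)$ and $y$. There are at most $N/\kappa$ row classes in expectation. A non-pivot $z=x+y$ is *row-eligible* if $\delta(x)\le R_{e(z)}$. Define $\delta(y)$, column classes and column eligibility symmetrically.

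*The procedure.* Do the following for rows, and then for columns.

1. For each sum $x+y$, test the first level $j$ with $R_j<\delta(x)$, if there is one.
2. Sample $\sqrt\kappa$ members of each class, with replacement, and try all plans on them. Choose the plan that fails on the fewest eligible sampled members.
3. Try the chosen plan on the whole class.

This takes $O(N)$ expected time. Its analysis needs three claims.

**Claim 1.** In expectation, only $O(N/\kappa)$ non-pivots $x+y$ have both $\delta(x)>R_{e-1}$ and $\delta(y)>R_{e-1}$.

Call $z$ *row-light* if at most $\kappa^4$ sums of its row lie within $2K$ ranks of it. Define column-light similarly. Among $5K$ consecutive sums, at most $5\kappa^2$ rows and $5\kappa^2$ columns occur more than $\kappa^4$ times. So only $O(N/\kappa^2)$ sums are light in neither sense.

Let $\rho(z)$ be the smaller of the distances from $z$ to its $K$-th predecessor and its $K$-th successor. Let $V(z)$ be the next $K$ sums on that side. Order the row-light sums of row $x$ by $\rho$.

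Any sum lies in $V(z)$ for at most $\kappa^4$ of them, so the first $h$ sets $V(z)$ cover at least $h\kappa^2$ sums. They contain no anchor with probability at most $\exp(-h\kappa/n)$. Hence, in expectation, all but $n/\kappa$ row-light sums of the row satisfy $\delta(x)\le\rho(z)$. Columns are symmetric.

With probability $1-O(1/\kappa)$, no pivot is within $K$ ranks of $z$. Since the cell of $z$ at level $e-1$ contains a pivot, we then have $\rho(z)\le R_{e-1}$. This proves Claim 1.

Let $W_j$ be the size of the level-$j$ cell of $z$. A plan *fits* $z$ if
$$2^{h_{a+1}+\dots+h_b}\ge\frac{W_a}{\kappa^8W_b}\qquad\text{for all }0\le a<b\le e(z).$$

**Claim 2.** Each row class has a plan, not depending on the $a_j,a'_j$, such that in expectation only $O(N/\kappa)$ row-eligible sums are not fitted by the plan of their class.

Let $\mu$ be the distribution of $x+y+y^*$ for independent uniform $x\in X$ and $y,y^*\in Y$. For the class $(p,y)$, put $M(r)=\mu(B(p+y,r))\in[n^{-3},1]$, and define
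$$H_j=\sum_{i=1}^j\log\frac{M(4R_{i-1})}{M(R_i)},\qquad h_j=\beta\lfloor H_j/\beta\rfloor-\beta\lfloor H_{j-1}/\beta\rfloor .$$
The intervals $(R_i,4R_{i-1}]$ overlap at most three times. So $H_C\le9\log n$, and $h$ is a plan. By telescoping,
$$2^{h_{a+1}+\dots+h_b}\ge \frac{M(4R_a)}{\kappa M(R_b)}.$$

Call a pair $(z,y^*)$ *bad* if, for some $a<b$,
$$\frac{\mu(B(z+y^*,2R_a))}{\mu(B(z+y^*,2R_b))}<\frac{W_a}{\kappa^7W_b}. \tag{2}$$
Let $z=x+y$ be row-eligible, and let $y^*$ attain $\delta(x)$. For $b\le e$, the point $z+y^*$ is within $R_b$ of $p(x)+y$. So $M(4R_a)/M(R_b)$ is at least the left side of (2). The plan therefore fits $z$ unless $(z,y^*)$ is bad.

To count bad pairs, fix $y^*$, levels $a<b$, and a level-$a$ cell $U$. Let $U^+$ be the union of the balls $B(z+y^*,2R_b)$ over $z\in U$. It lies inside each $B(z+y^*,2R_a)$. Thus a level-$b$ cell containing a sum $z$ that satisfies (2) has size less than
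$$|U|\,\kappa^{-7}\,\mu(B(z+y^*,2R_b))/\mu(U^+).$$
Take one such $z$ per cell. Their balls overlap at most five times, so these cells hold at most $5|U|/\kappa^7$ sums.

Hence there are $O(nC^2N/\kappa^7)$ bad pairs. A bad pair matters only if $x+y^*$ is marked, which has probability $O(\kappa^5/n)$. This proves Claim 2.

**Claim 3.** A fixed plan that fits $z$ fails on it with probability $O(C/\kappa)$.

Suppose a pivot last shares a cell with $z$ at level $a$. There are at most $W_a$ such pivots. For $a<b\le e$, its signature agrees with that of $z$ through level $b$ with probability at most
$$4^{-(h_{a+1}+\dots+h_b)}\le(\kappa^8W_b/W_a)^2.$$
Also, some pivot always agrees with $z$ through level $e-1$.

First suppose $W_{e-1}>\kappa^{33}$. As $W_e\le\kappa^8$, the probability that some pivot agrees through level $e$ is at most $\sum_{a<e}\kappa^{32}/W_a\le C/\kappa$. If none does, the first differing field is at level $e$, which settles $z$.

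Now suppose $W_{e-1}\le\kappa^{33}$. The probability that some pivot with $W_a>\kappa^{83}$ agrees through level $e-1$ is at most $C\kappa^{82}/\kappa^{83}$. If none does, the pivot $p$ that we find shares with $z$ a cell that is not big. Then $t(p)=t(z)$ settles $z$. This proves Claim 3.

By Claims 2 and 3, the best plans of the classes fail on $O(CN/\kappa)$ eligible sums in expectation. By Hoeffding's inequality and a union bound over plans, choosing from a sample adds an expected fraction $O(\kappa^{-1/5})$ of each class. The same holds for columns.

If $R_e<\delta(x)\le R_{e-1}$, Step 1 tests level $e$, and similarly for $\delta(y)$. Every remaining sum is counted by Claim 1. ∎

### 5.3 Finishing the Tree

Inside small cells we use the range reduction of signature sort [2].

*Proof of Theorem 12.* Build the tree of big cells from the pivots. Using Lemma 15, group the sums by their cell at level $t(z)$, and attach each group to its big parent. Each group has at most $\kappa^{100}$ sums.

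A *task* consists of levels $a<b$, a cell of level $a$, and one representative of each level-$b$ cell inside it. It asks for the cell tree between these levels. Each nonsingleton group is a task with $b=C$, and tasks with $b=a+1$ are trivial.

For any other task, choose $\min(b-a,\log^{1/4}n)$ evenly spaced levels in $(a,b]$, ending at $b$. Compute signatures with $202\beta$ bits at each chosen level. Radix sort the signatures of all tasks together. From the common prefixes of neighbors, build each task's compressed trie of fields in linear time.

For each pair of neighbors, check by fingerprints that they share a cell at their last common field. If all checks pass, the trie is the cell tree restricted to the chosen levels. Each branching node and its children then form a new task, whose solution replaces that node.

Each round at most doubles the total task size and divides the level ranges by about $\log^{1/4}n$. So there are $O(1)$ rounds, each taking $O(N)$ time.

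A check can fail only if two cells of one level in the group have equal fields. This has probability at most $2C\kappa^{200}/\kappa^{202}\le1/\kappa$. In that case, build the group's tree level by level from fingerprints, at polylogarithmic cost per sum. ∎

## 6 Siblings Have Few Differences

Call level $j$ *wide* if $R_{j-1}>2R_j$. The *key* of an ordered pair of members of a family consists of their level and the difference of their indices.

**Lemma 16 (Few Differences).** Suppose that the families of each wide level have at most $N/\log^{40}n$ members in total. Then one can discard at most six members of each family, and $O(N/\log n)$ further members, so that the remaining pairs have $O(N/\log^3n)$ distinct keys.

The algorithm never needs to find the discarded members. Step 1 of the proof amplifies by many-fold sums, in the spirit of Kikuchi graphs [15]. Step 2 uses the decay of information along a random walk, as in [17].

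*Proof.* Families of levels that are not wide have two members, and we discard both. Fix a representative of every other member.

Put $\ell=\log^3n$ and $T=\log^{15}n$, and let $A$ be a power of two in $[8T,16T)$. Let $\mu_k$ be the distribution of a sum of $k$ independent uniform elements of $Z$. Call a point $s$ *$(j,k)$-stiff* if
$$\mu_k(B(s,AR_{j-1}))<2\mu_k(B(s,R_j)).$$
We use two facts.

**(S1)** Two $(j,k)$-stiff points within $(A-1)R_{j-1}$ of each other are within $2R_j$. Otherwise their small balls are disjoint and both lie in each large ball. The point with the lighter small ball would then not be stiff.

**(S2)** A point in the support of $\mu_k$ fails to be $(j,k)$-stiff for only $O(k\log^2n)$ levels $j$. Indeed, the mass of a ball around it lies between $(2n)^{-k}$ and 1. The mass doubles across $(R_j,AR_{j-1}]$ for each such $j$, and these intervals overlap $O(\log A)$ times.

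*Step 1: most representatives have a summand in a small set.* Call a representative $z$ at level $j$ *loose* if, for $\theta\sim\mu_{\ell-2}$, the point $z+\theta$ is $(j,\ell)$-stiff with probability at most $1/2$. For fixed $\theta$, (S1) allows at most three members of a family to give stiff points. So at most six members of a family are not loose. Discard them.

The loose representatives $x+y$ at level $j$ form the edge set $G_j$ of a graph on $Z$. Let $S_j$ be the set of vertices of degree at least $n/\ell^2$. Then
$$|S_j|\le2\ell^2|G_j|/n,\qquad |G_j|\le N/\log^{40}n,\qquad \textstyle\sum_j|G_j|\le2N. \tag{3}$$
Let $G'_j$ consist of the edges that avoid $S_j$.

Draw $u_1,\dots,u_\ell\in Z$ independently. Condition on one specified pair of them being a given edge of $G'_j$. Their total fails to be $(j,\ell)$-stiff with probability at least $1/2$. Some other pair is also an edge of $G'_j$ with probability at most $\binom\ell2/(2\ell^2)\le1/4$.

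The events that a specified pair is the only such edge are disjoint. So the total fails to be stiff with probability $\Omega(\ell^2|G'_j|/N)$. Summing over $j$ and using (S2),
$$\sum_j|G'_j|=O(N\log^2n/\ell)=O(N/\log n).$$
Discard these members as well.

*Step 2: the summands in $S_j$ determine the difference.* Fix $j$ with $S_j\ne\emptyset$, and write $R=R_{j-1}$. Start a walk at a uniform $u\in S_j$. Each step adds a uniform $v\in Z$ and an independent uniform integer $\xi\in[-2R,2R]$.

Let $O_k$ be the position after $k$ steps. Let $P_k(o)$ be the conditional distribution of $u$ given $O_k=o$. By the Markov property,
$$I(u;O_k)-I(u;O_{k+1})=\mathbb E\,D_{\mathrm{KL}}\bigl(P_k(O_k)\,\|\,P_{k+1}(O_{k+1})\bigr).$$
These terms sum to at most $\log(2n)$. By Pinsker's inequality, there is $k<T$ for which the expected total variation distance between $P_k(O_k)$ and $P_{k+1}(O_{k+1})$ is $O(\log^{-7}n)$. Fix this $k$.

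Write $O_k=u+t$, where the displacement $t$ is independent of $u$. A *witness* for $u+t$ is a fresh $k$-step walk conditioned to end there. Let $u^*$ be its start and $\theta^*$ the sum of its $k$ elements of $Z$. Averaged over $u$ and $t$, the distribution of $\theta^*$ is $\mu_k$.

Given $t$, call $(u,v)\in S_j\times Z$ *steady* if both of the following hold:

1. For more than $3/4$ of the values $\xi$, the distance between $P_k(u+t)$ and $P_{k+1}(u+t+v+\xi)$ is at most $1/10$.
2. With probability at least $9/10$ over the witness, $\theta^*+v$ is $(j,k+1)$-stiff.

Let $\varepsilon_j$ be the sum, over $1\le i\le T$, of the probability that a sample of $\mu_i$ is not $(j,i)$-stiff. By (S2), $\sum_j\varepsilon_j=O(T^2\log^2n)$. By Markov's inequality, we can fix $t$ so that only an $O(\log^{-7}n+\varepsilon_j)$ fraction of pairs is not steady.

Write each remaining representative as $u+v$ with $u\in S_j$, and discard it if $(u,v)$ is not steady. By (3), the number discarded over all levels is
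$$O\Bigl(\ell^2\sum_j(\log^{-7}n+\varepsilon_j)|G_j|\Bigr)=O(N/\log n).$$

Now fix $u,u'\in S_j$. Suppose $u+v_i$ and $u'+v'_i$ are remaining representatives in a common family, for each of $i=1,2$. Put $\Delta_i=u+v_i-u'-v'_i$, so that $|\Delta_i|<R$. We claim that $|\Delta_1-\Delta_2|\le4R_j$.

Since $|\Delta_1|<R$, some $\xi$ satisfies the bound in condition 1 for $(u,v_1)$ while $\xi+\Delta_1$ satisfies it for $(u',v'_1)$. These two steps end at the same point. So $P_k(u+t)$ and $P_k(u'+t)$ are within distance $1/5$.

Couple the two witnesses so that they have the same start with probability at least $4/5$. Call their sums $\theta^*$ and $\theta^{**}$. Since $1/5+4/10<1$, there is an outcome with equal starts in which all four points $\theta^*+v_i$ and $\theta^{**}+v'_i$ are stiff.

In this outcome $\theta^*-\theta^{**}=u-u'+\zeta$, where $\zeta$ comes from the noise terms and $|\zeta|\le4kR$. Hence
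$$(\theta^*+v_i)-(\theta^{**}+v'_i)=\Delta_i+\zeta ,$$
which has magnitude at most $(A-1)R$. By (S1), $|\Delta_i+\zeta|\le2R_j$ for both $i$. The claim follows.

Each pair $(u,u')$ therefore accounts for $O(1)$ differences of indices. By (3), the number of keys is $O(\sum_j|S_j|^2)=O(\ell^4N/\log^{40}n)$. ∎

## 7 Sorting X+Y

### 7.1 The Self-Reduction

*Proof of Theorem 1.* The reduction is as follows.

> **Algorithm 1**
>
> 1. Compute $X',Y'$ by Theorem 9, with $c=44$.
> 2. Sample $\log^{42}n$ consecutive pairs in the order of $X'+Y'$, using Lemmas 4 and 13. For each, find the length $2^k$ of the shortest dyadic interval containing both. Let the $R_j$ be all these $2^k$ and $2^{k-1}$, together with $2^L$ and 1.
> 3. Build the cell tree of $X'+Y'$ by Theorem 12.
> 4. Choose a uniform reference member in each family. Give every member the key of its pair with the reference, stored modulo $Q$.
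> 5. Call a key *popular* if it occurs at least $\log^2n$ times. Sort the distinct popular keys using Lemma 13(a).
> 6. In each family, list the members with popular keys in key order, followed by the others. Apply Lemma 8(a) to sort this list by the *real* order of the representatives.
> 7. Read off the leaves from left to right, and apply Lemma 8(b) with the real order.

Step 7 ensures that the output is sorted. We bound the time.

Steps 1–4 take $O(N)$ expected time, apart from the small instances, and $C=O(\log^{42}n)$. There are $O(N/\log^2n)$ popular keys and a comparison costs $O(\log n)$, so Step 5 takes $O(N)$ time. Counting the keys and forming the lists of Step 6 are radix sorts.

If level $j$ is wide, no sampled length $2^k$ lies in $(R_j,R_{j-1}]$. Take a union bound over the $O(L^2)$ possible ranges. With high probability, at most $N/(2\log^{40}n)$ consecutive pairs have their length in this range. A level-$j$ family with $s\ge2$ members contains $s-1$ such pairs. So Lemma 16 applies.

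In Step 6, a family of size $s$ costs $O(s)$. It costs a further $O(\log s)$ for each member whose key is unpopular or whose representative lies in $\mathcal B$. There are three sources of such members.

- *Keys outside the set given by Lemma 16.* If the family has $b$ discarded members, the expected number of these is at most $b+(b/s)s=2b$. Six discarded members per family contribute $O(\sum\log s)=O(N)$. The other discarded members contribute $O(N)$.
- *Unpopular keys inside that set.* These belong to $O(N/\log n)$ members.
- *Representatives in $\mathcal B$.* There are at most $C|\mathcal B|$ such members.

So Step 6 takes $O(N)$ expected time.

The leaf order in Step 7 arises from the order of $X'+Y'$ by moving at most $C|\mathcal B|$ contiguous subtrees. The real order arises from it by moving $|\mathcal B|$ single sums. Each move changes at most three successors. By Lemma 8(b), Step 7 takes $O(N+C|\mathcal B|\log^2n)$ time, which is $O(N)$ in expectation. ∎

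### 7.2 Applying the Self-Reduction

We finish by tabulating a decision tree for tiny instances, a device used for example in [23].

*Proof of Theorem 2.* Apply Theorem 1, and apply it again to each resulting instance. At an expected cost of $O(n^2)$, this leaves $O(n^2/d^2)$ instances of size $d=(\log\log n)^{O(1)}$.

On these, the algorithm of Lemma 5 has a decision tree of depth $O(d^2)$ and size $2^{O(d^2)}=n^{o(1)}$. Keep one copy of this tree, initially empty, and walk each instance down it. When a branch is missing, run Lemma 5 and add its path and output. All additions together cost $n^{o(1)}$, and each walk costs $O(d^2)$. ∎

*Proof of Corollary 3.* Given $k$ lists of $n$ reals, form four lists $A_1,\dots,A_4$ of $n^{k/4}$ partial sums each. Sort $A_1+A_2$ and $A_3+A_4$, and scan them in opposite directions. ∎

## 8 Future Work

The algorithm is randomized, its constants are enormous, and it compares linear forms with many terms. Is there a deterministic $O(n^2)$-time algorithm, or one that only compares sums with sums? We also use quadratic working space. Can the sums be streamed in order within the same time and much less space?

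## A Rescaling

We group the atoms into bands of magnitude, somewhat like the layers of Vavasis and Ye [14], and move the bands closer together.

*Proof of Lemma 11.* Order the atoms by absolute value and regard each as a linear form in $(\phi,r)$. An atom is *basic* if its form is independent of the earlier ones. We may prescribe $a'$ freely on basic atoms.

Give the basic zero atoms the value 0. Then all zero atoms stay zero, and we omit them from now on. Call the other atoms $a_1,\dots,a_K$, where $K\le3n$. Expansion in the basis gives $a_i=\sum_{b\le i}\alpha_{ib}a_b$, and the same identity for $a'_i$. Here $\alpha_{ib}=0$ unless $b$ is basic.

*Heights.* Put $\ell_0=\lceil4\log n\rceil$. For $b\le i$, define
$$\operatorname{len}(b,i)=\ell_0+\lceil\log\max(1,|\alpha_{ib}|)\rceil .$$
Let $h_i$ be the largest total length of the steps of a strictly increasing index sequence ending at $i$. Then $h_i-h_b\ge\operatorname{len}(b,i)$ for $b<i$.

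We claim that $h_K=O(n\log n)$. Let $B_0$ be a nonsingular square matrix obtained by restricting the basic vectors $c_k$ to suitable columns. In an increasing sequence, consider the steps $(b_s,i_s)$ with $|\alpha_{i_sb_s}|>1$. They involve only vectors $c_k$, with $b_s$ basic and $i_s$ not basic. Hence $b_1<i_1<b_2<i_2<\cdots$, and the matrix $(\alpha_{i_sb_t})$ is triangular.

Replacing each row $b_s$ of $B_0$ by row $i_s$ therefore multiplies its determinant by $\prod_s\alpha_{i_sb_s}$. The old determinant is a nonzero integer, and the new one has magnitude at most $(16n)^m$ by Hadamard's inequality. So
$$h_K\le K(\ell_0+1)+m\log(16n).$$
The same argument bounds every single length by $\Lambda=\ell_0+\lceil m\log(16n)\rceil$.

*Bands.* Set $t_1=|a_1|$ and $g_1=0$. For $i>1$ there are two cases.

- If $|a_i|<2^\Lambda t_{i-1}$, find by doubling the number $t_i=2^kt_{i-1}$ with $t_i\le|a_i|<2t_i$. Set $g_i=g_{i-1}+k$.
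- Otherwise, set $t_i=|a_i|$ and $g_i=g_{i-1}+\Lambda$.

Thus $t_i/t_b\ge2^{g_i-g_b}$ for $b<i$, with equality if $g_i-g_b<\Lambda$.

Call $b<i$ a *link* if $g_i-g_b<\operatorname{len}(b,i)$. A *band* is a maximal interval $[f,l]$ of indices in which every consecutive pair is spanned by a link. A minimal cover of a band by links spans each consecutive pair at most twice. So $g_l-g_f\le2(h_l-h_f)$.

For $i$ in the band $[f,l]$, put
$$E_i=h_l+3h_f+g_i-g_f,\qquad \lambda_i=2^{E_i}/t_i .$$
Then $\lambda_i$ is constant on the band, and $3h_f\le E_i-h_i\le3h_l$. In particular $E_i=O(n\log n)$. If $b$ lies in an earlier band than $i$, both $E_i-E_b$ and $g_i-g_b$ are at least $\operatorname{len}(b,i)$.

*New values.* For basic $b$, compute $a_b/t_b$ to $\Lambda$ binary places by long division, rounding toward zero. Let $a'_b$ be $2^{E_b}$ times the result. For basic $b\le i$ we have
$$|a'_b-\lambda_ia_b|\le4\cdot2^{E_i-\operatorname{len}(b,i)}.$$
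Indeed, within a band the error is at most $2^{E_b-\Lambda}$. For an earlier band, each of the two terms has magnitude at most $2\cdot2^{E_i-\operatorname{len}(b,i)}$.

Multiplying by $|\alpha_{ib}|$ and summing gives $|a'_i-\lambda_ia_i|\le12n\,2^{E_i-\ell_0}$. In particular $|a'_i|\le3\cdot2^{E_i}$.

Now let $b\le i$ be arbitrary. Within the band of $i$, use this bound for $b$. For an earlier band, bound the two terms separately again. In either case,
$$|a'_b-\lambda_ia_b|\le12n\,2^{E_i-\ell_0}\le12n^{-3}\lambda_i|a_i| .$$
Taking $i$ last among atoms of equal magnitude gives property 2.

Finally, solve for $\phi'$ using $B_0$, with the other coordinates set to zero. Multiply everything by $2^\Lambda|\det B_0|$ to obtain integers of $O(n\log n)$ bits.

*Time.* Heights and bands take $O(K^2)$ word operations. Doubling and long division take $O(K\Lambda)=\tilde O(n^{3/2})$ real operations.

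Gaussian elimination modulo a random prime of size $n^{O(1)}$ finds the basic vectors and $B_0$ in $\tilde O(n^{3/2})$ time. It is correct unless the prime divides one fixed nonzero minor, so it succeeds with high probability.

Compute $\det B_0$, its adjugate and the $\alpha_{ib}$ modulo $\tilde O(\sqrt n)$ word-size primes that do not divide the determinant. Use Strassen multiplication and the inversion algorithm of [4], and recombine by fast Chinese remaindering [13]. This takes $\tilde O((\sqrt n)^{3.81})=o(n^2)$ time.

The vectors $\phi',r'$ then require $\tilde O(n)$ products of $\tilde O(\sqrt n)$-bit numbers. Compute these by fast multiplication, shift them into place, and propagate carries once per output entry. The total time is $O(n^2)$. ∎
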